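\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\mf}{m_{\mathrm{MF}}}

\title[The random-field Ising model on $\Z^d$]{Approximate interfaces and the first-order transition of the random-field Ising model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1978 Aharony predicted, from mean-field theory, that the Ising model in a strong random field with two values $\pm b$ orders through a first-order transition. We prove this for the nearest-neighbor model on $\Z^d$. For every $b$ beyond the mean-field tricritical value and all large $d$, the energy and the spontaneous magnetization jump at the same value of the coupling. The location and the size of the jump converge to their mean-field values. For Gaussian fields, the argument gives long-range order at every point of the mean-field ferromagnetic phase, again for large $d$. The proof builds on the idea, used by Peled and Samotij for the hard-core model, that high-dimensional interfaces have far fewer approximate shapes than exact ones.
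\end{abstract}

\maketitle

\section{Introduction}

The \emph{random-field Ising model} is the basic example of a spin system with quenched disorder. Let $D=2d$ and let $(g_v)_{v\in\Z^d}$ be independent copies of a symmetric random variable $g$ with $\Ex e^{\varepsilon g^2}<\infty$ for some $\varepsilon>0$. In a finite volume, the model with coupling $\beta>0$ and uniform field $h$ gives a configuration $s$ of $\pm1$ spins a probability proportional to $\exp \cH^{\beta,h}(s)$, where
\[
\cH^{\beta,h}(s)=\frac{\beta}{D}\sum_{uv}s_us_v+\sum_v (g_v+h)s_v
\]
and the first sum is over edges. The temperature is absorbed in the parameters. Let $f_d(\beta,h)$ be the limit of the expected logarithm of the partition function per vertex. Let $m_d(\beta)$ be the disorder average of the magnetization in the plus state at $h=0$. It is standard \cite{AW,Bo} that $f_d$ is convex, that $m_d(\beta)$ is its right derivative in $h$ at $h=0$, and that $m_d(\beta)>0$ exactly when there are almost surely several Gibbs measures.

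Imry and Ma \cite{IM} predicted that a weak random field destroys long-range order when $d\le2$, but not when $d\ge3$. The first statement was proved by Aizenman and Wehr \cite{AW}. The second was proved by Imbrie \cite{Im} at zero temperature and by Bricmont and Kupiainen \cite{BK} at low temperature. Ding and Zhuang \cite{DZ} found a short proof, and Ding, Liu and Xia \cite{DLX} reached all temperatures below the critical temperature of the pure model. These proofs of order require weak disorder, and they do not say how the order is lost when the disorder is strong.

Mean-field theory offers an answer. Put
\[
\Lambda(x)=\Ex\log 2\cosh(x+g),\qquad V_\beta(m)=\tfrac{\beta}{2}m^2-\Lambda(\beta m),
\]
and let $\mf(\beta)$ be the largest global minimizer of $V_\beta$. For Gaussian $g$ this function is continuous \cite{SP}. Aharony \cite{Ah} observed that if $g=\pm b$ and $\tanh^2 b>1/3$, then $\mf$ jumps from $0$ to a value $m_*>0$ at some coupling $\beta_*$. Salinas and Wreszinski \cite{SW} confirmed this on the complete graph.

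Whether the jump survives on a lattice has long been debated. Numerical work points to a continuous transition for $d=3$ \cite{FM}, while a discontinuous one was reported for $d=4$ at zero temperature \cite{SB}. For a class of models without disorder, Biskup and Chayes \cite{BC} proved that a jump in mean-field theory forces a jump in high dimensions. Their method needs reflection positivity, which a random field destroys. We know of no rigorous result on the order of the ferromagnetic transition of the random-field Ising model on $\Z^d$, for any $d\ge 3$. Our main theorem establishes Aharony's prediction in high dimensions, on his entire first-order line at positive temperature.

\begin{thm}\label{thm:main}
Let $g$ be uniform on $\{-b,b\}$, where $\tanh^2b>1/3$. For every $\varepsilon>0$ and $\bar\beta>\beta_*$ there is a $d_0$ such that, for each $d\ge d_0$, there is a $\beta_d$ with $|\beta_d-\beta_*|\le\varepsilon$ and the following properties.
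\begin{enumerate}[(i)]
\item If $\beta<\beta_d$, then $m_d(\beta)\le\varepsilon$.
\item If $\beta_d\le\beta\le\bar\beta$, then $|m_d(\beta)-\mf(\max\{\beta,\beta_*\})|\le\varepsilon$.
\item The derivative of $f_d(\cdot,0)$ jumps at $\beta_d$ by at least $m_*^2/2-\varepsilon$.
\end{enumerate}
\end{thm}

The proof also yields long-range order at strong disorder for other fields. Call a minimizer of $V_\beta$ \emph{nondegenerate} if $V_\beta''>0$ there.

\begin{thm}\label{thm:order}
Suppose that $V_\beta$ has exactly two global minimizers and that they are nondegenerate. Then $m_d(\beta)\to\mf(\beta)>0$ as $d\to\infty$. For Gaussian $g$ this applies whenever $\mf(\beta)>0$, that is, whenever $\beta\,\Ex\cosh^{-2}g>1$.
\end{thm}

The fields here are of the order of $d$ times the interaction across one edge.

\begin{remark}
As in \cite{BC}, we show that the magnetization below the transition is small. We do not show that it vanishes. We also do not treat zero temperature.
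\end{remark}

The central idea comes from the work of Peled and Samotij \cite{PS} on the hard-core model, which continues that of Sapozhenko \cite{Sa}, Galvin and Kahn \cite{GK} and Peled \cite{Pe}. Interfaces are too numerous for a union bound. So one disposes of the irregular interfaces directly, and sorts the regular ones into few classes by means of a sparse random sample. Our interfaces are not odd cutsets, and no symmetry such as the shift of \cite{PS} relates the competing phases. We therefore prove a new approximation theorem and replace the shift by an entropy inequality. Contours and entropy were combined earlier by Peled and Spinka \cite{PSp}, for models with symmetric phases and no disorder.

Several other ingredients are borrowed. The multiscale grouping of defects goes back to Fr\"ohlich and Spencer \cite{FS} and G\'acs \cite{Ga}. Conditioning the free energy on part of the field is from \cite{AW}. Controlling its fluctuations over coarse-grained sets is from \cite{FFS,DZ}. Cutting at places where the profile has relaxed to a minimizer is familiar from Kac models \cite{LMP}.

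\section{Preliminaries}

\subsection{Notation}

\noindent{\bf The torus.}
We work on $\T=(\Z/L\Z)^d$, where $L$ is a large power of $2$, and put $N=L^d$. For $K\subseteq\T$, let $\partial K$ be its edge boundary and let $K^{+r}$ be the set of vertices within graph distance $r$ of $K$. The operator $P$ averages over neighbors: $P\phi(v)=D^{-1}\sum_{u\sim v}\phi(u)$.

\smallskip\noindent{\bf Probability.}
The symbol $\Ex$ averages over both the field and the spins, and $\Ent$ is Shannon entropy. The \emph{variational inequality} states that $\Ent(\xi)+\Ex\phi(\xi)\le\log\sum_x e^{\phi(x)}$ for $\xi$ with values in a finite set, with equality for the Gibbs distribution.

A random variable $W$ is \emph{$a$-subgaussian} if $\Ex e^{\gamma W}\le e^{\gamma^2a}$ for all real $\gamma$. If $\phi$ is bounded or Lipschitz, then $\phi(g)-\Ex\phi(g)$ is subgaussian, with a parameter depending only on the bound or the Lipschitz constant and on the law of $g$. Parameters add for sums of martingale differences. By H\"older's inequality they add, up to a constant factor, for any sum of boundedly many terms.

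\smallskip\noindent{\bf Constants.}
The constants $c,C>0$ depend only on the law of $g$ and on $\beta_*$. The constants $c',C'>0$ may also depend on a small parameter $\delta$. We take $\delta$ small, then $d$ large, and then $L\to\infty$. The notation $o(N)$ refers to the last limit.

\subsection{Finitized version of the problem}

Let $Z^{\beta,h}(g)$ be the partition function on $\T$ and let $f_L=N^{-1}\Ex\log Z^{\beta,h}(g)$. Put $\bar m=\Ex s_v$ and $\bar e=\Ex s_us_v$ for an edge $uv$. Then $\nabla f_L=(\bar e/2,\bar m)$. The FKG inequality for the spins and the Harris inequality for the field give $\bar e\ge\bar m^2$. For $m\in[-1,1]$ define
\[
\Delta_m(\beta,h)=\Ex(s_u-m)(s_v-m)=(\bar e-\bar m^2)+(\bar m-m)^2 .
\]
Thus
\begin{equation}\label{eq:pure}
\Delta_m\le\delta\quad\Longrightarrow\quad|\bar m-m|\le\sqrt\delta\ \text{ and }\ |\bar e-m^2|\le3\sqrt\delta .
\end{equation}
The following quantity measures how far the parameters must be moved to reach a nearly pure phase of magnetization $m$:
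\[
w_m=\inf\{w\ge0:\Delta_m(\beta-2w,2mw)\le\delta\}.
\]
Most of the paper is devoted to the next statement. In it, $\beta_*$ is any coupling that satisfies the hypothesis.

\begin{thm}\label{thm:fin}
Let $\cW$ be the set of global minimizers of $V_{\beta_*}$ and suppose that all of them are nondegenerate. For every small $\delta>0$ there is a $d_0$ such that, if $d\ge d_0$ and $|\beta-\beta_*|\le\delta^3$, then $\min_{m\in\cW}w_m\to0$ as $L\to\infty$.
\end{thm}

\subsection{Tools}

The first lemma is a standard bound on the bias caused by a random choice. For its use in chaining, see \cite{AAV}.

\begin{lemma}\label{lem:select}
Let $Y$ take finitely many values. For each value $i$, let $W_i$ be an $a_i$-subgaussian variable on the same probability space. Then $|\Ex W_Y|\le2\sqrt{\Ent(Y)\,\Ex a_Y}$.
\end{lemma}
\begin{proof}
Let $p_i$ be the probability that $Y=i$. Then $\Ex[p_Y\exp(\gamma W_Y-\gamma^2a_Y)]\le\sum_ip_i=1$. By Jensen's inequality, $\gamma\Ex W_Y\le\gamma^2\Ex a_Y+\Ent(Y)$. Now optimize over $\gamma$.
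\end{proof}

The second identifies the limiting free energy. Part (b) follows the known method of conditioning on a few spins, see \cite{JKR}.

\begin{lemma}\label{lem:mf}
(a) If $m$ minimizes $V_{\beta_*}$, then $f_L(\beta,h)\ge-V_{\beta_*}(m)+\frac{\beta-\beta_*}{2}m^2+hm$.

(b) $f_L(\beta_*,0)\le-\min V_{\beta_*}+CD^{-1/4}$.
\end{lemma}
\begin{proof}
For (a), apply the variational inequality to independent spins with means $\tanh(\beta_*m+g_v)$, and use $\Ex\tanh(\beta_*m+g)=m$.

For (b), let $R$ contain each vertex independently with probability $D^{-1/2}$. Then $\sqrt D\,P(s1_R)$ estimates $Ps$ with mean square error at most $D^{-1/2}$ at each vertex. Fix an $R$ for which both $|R|$ and the total mean square error are at most $3N/\sqrt D$. Let $Y=s|_R$ and $\theta_v=\Ex[s_v\mid Y]$. Since $P\theta$ is the best predictor of $Ps$ given $Y$,
\[
\Ex\langle s,Ps\rangle\le\Ex\langle\theta,P\theta\rangle+CND^{-1/4}\le\Ex\|\theta\|_2^2+CND^{-1/4}.
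\]
The variational inequality at each vertex, followed by Lemma~\ref{lem:select}, gives
\begin{align*}
\Ent(s\mid g)+\Ex\langle g,s\rangle&\le\Ent(Y)+\Ex\sum_v\big(\log2\cosh(\beta_*\theta_v+g_v)-\beta_*\theta_v^2\big)\\
&\le\Ex\sum_v\big(\Lambda(\beta_*\theta_v)-\beta_*\theta_v^2\big)+CND^{-1/4}.
\end{align*}
Add $\beta_*/2$ times the first estimate to the second.
\end{proof}

\begin{lemma}\label{lem:box}
Let $Q$ be a box with all sides at most $l$ and let $A\subseteq Q$. Then $\min\{|A|,|Q\setminus A|\}$ is at most $l$ times the number of edges between $A$ and $Q\setminus A$.
\end{lemma}
\begin{proof}
Join each vertex of $A$ to each vertex of $Q\setminus A$ by changing the coordinates in order. There are at least $\frac12|Q|\min\{|A|,|Q\setminus A|\}$ such paths, and an edge lies on at most $\frac12l|Q|$ of them.
\end{proof}

\begin{lemma}\label{lem:wells}
(a) Let $g=\pm b$ with $\tanh^2b>1/3$. There is a $\beta_*$ such that the set of global minimizers of $V_\beta$ is $\{0\}$ for $\beta<\beta_*$, is $\{0,\pm m_*\}$ for $\beta=\beta_*$, and is $\{\pm\mf(\beta)\}$ for $\beta>\beta_*$. On $[\beta_*,\infty)$ the minimizers are nondegenerate and $\mf$ is continuous and positive.

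(b) For Gaussian $g$, the hypothesis of Theorem~\ref{thm:order} holds if $\beta\Lambda''(0)>1$, and otherwise $\mf(\beta)=0$.
\end{lemma}
\begin{proof}
With $x=\beta m$ we minimize $x^2/(2\beta)-\Lambda(x)$, whose derivative is $u(x)=x/\beta-\Lambda'(x)$. In case (a), put $a=\cosh2b>2$. Then
\[
\Lambda'(x)=\frac{\sinh2x}{\cosh2x+a},\qquad\Lambda'''(x)=\frac{4\sinh2x\,(a^2-2-a\cosh2x)}{(\cosh2x+a)^3}.
\]
So on $(0,\infty)$ the function $u'$ first strictly decreases and then strictly increases. Hence $u$ passes from negative to positive values at most once there, and $u'>0$ at that point. Define $1/\beta_*=\sup_{x>0}2(\Lambda(x)-\Lambda(0))/x^2$. The supremum exceeds $\Lambda''(0)$, so it is attained. This gives the description of the minimizers, and continuity follows from the implicit function theorem.

In case (b), $\Lambda''$ is an even, log-concave, analytic function that vanishes at infinity. It therefore strictly decreases on $(0,\infty)$, and $u$ is strictly convex there.
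\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:order}, assuming Theorem~\ref{thm:fin}]
Call $(e,\mu)$ a \emph{slope at $\beta$} if $(e/2,\mu)$ is a subgradient of $f_d$ at $(\beta,0)$. We use four consequences of convexity.
\begin{itemize}
\item The largest $\mu$ among the slopes at $\beta$ is $m_d(\beta)$, and the set of slopes is symmetric under $\mu\mapsto-\mu$.
\item Every slope has $\mu^2\le e$, because subgradients are convex combinations of limits of gradients of the $f_L$.
\item The coordinate $e$ is nondecreasing in $\beta$.
\item If the only minimizers of $V_\beta$ are $\pm\mf(\beta)$, then $e\to\mf(\beta)^2$ as $d\to\infty$ for all slopes at $\beta$. Indeed, $f_d(\cdot,0)$ converges to $-\min V_\beta$ by Lemma~\ref{lem:mf}, and the derivative of the limit is $\mf(\beta)^2/2$.
\end{itemize}
Under the hypothesis of Theorem~\ref{thm:fin}, each $\beta$ in $I=[\beta_*-\delta^3,\beta_*+\delta^3]$ has a slope with
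\begin{equation}\label{eq:slope}
|\mu-m|\le\sqrt\delta\quad\text{and}\quad|e-m^2|\le3\sqrt\delta
\end{equation}
for some $m\in\cW$. To see this, apply \eqref{eq:pure} at the parameters $(\beta-2w_m,2mw_m)$ and let $L\to\infty$ along a subsequence. Together with $\mu^2\le e$, this proves Theorem~\ref{thm:order}.

For Theorem~\ref{thm:main}, let $I_0$ and $I_1$ be the sets of $\beta\in I$ that have a slope satisfying \eqref{eq:slope} with $m=0$ and with $m=m_*$, respectively. These sets are closed and cover $I$. For large $d$, the left endpoint of $I$ is not in $I_1$ and the right endpoint is not in $I_0$. Since $e$ is monotone, no point of $I_0$ lies to the right of a point of $I_1$. So $I_0$ and $I_1$ are intervals that share an endpoint $\beta_d$. For small $\delta$ this proves (iii). It also proves (i), since all slopes at $\beta<\beta_d$ have $\mu^2\le e\le3\sqrt\delta$.

On $I_1$, the lower bound in (ii) is \eqref{eq:slope}. The upper bound follows from $\mu^2\le e$ by comparing with the right endpoint of $I$. The same reasoning gives (ii), for large $d$, on a neighborhood of each point of $[\beta_*+\delta^3,\bar\beta]$. Finitely many of these neighborhoods cover that interval.
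\end{proof}

\section{Outline of the argument}

Call the elements of $\cW$ \emph{wells}. In high dimensions the local magnetization $Ps$ is close to a well at most vertices. This alone does not give a jump, since domains belonging to different wells might be mixed in continuously varying proportions.

Suppose that all $w_m$ stay away from zero. We bound the free energy from above by cutting the torus along the domain walls. A domain of type $m$ is compared with the nearly pure phase found by moving the parameters by $w_m$. This comparison loses about $\delta w_m$ per vertex. The walls lose a further amount of order $t$, where $t$ counts the vertices far from all wells, plus $1/D$ for each edge between different wells. So the upper bound is smaller than the free energy itself, which is a contradiction. Three sources of error have to be controlled.

The first is the entropy of the walls. The number of connected walls of size $t$ grows like $\exp(\Theta(t\log D))$ already for edge cutsets \cite{LM}, and this overwhelms their cost. As in \cite{PS}, we discard the irregular walls and approximate the regular ones. Theorem~\ref{thm:approx} needs only $\exp(C't(\log D)^2/\sqrt D)$ approximations, up to a power of $N$.

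The second is the disorder, since the domains can adapt to the field. Proposition~\ref{prop:pure} bounds the partition function of a domain by a deterministic term plus a process with subgaussian increments. The same approximations, continued to coarser scales, show that this process contributes much less than $t$.

The third comes from small droplets, whose positions are too expensive to record. We group defects into clusters in such a way that the large clusters are cheap to locate. The small clusters then occupy a small fraction of every domain, for purely geometric reasons, and we erase them.

\section{The argument}

From now on, $\beta_*$ and $\cW$ are as in Theorem~\ref{thm:fin}, and $|\beta-\beta_*|\le\delta^3$. The set $\cW$ is a finite subset of $(-1,1)$. Put $V=V_{\beta_*}$ and $f_*=-\min V$. Unless stated otherwise, the spins are sampled with parameters $\pi=(\beta,0)$.

\subsection{Locating the interface}

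Let $T(x,g)=\tanh(\beta_*x+g)$ and $G(x)=\Ex T(x,g)$. The function $G$ is strictly increasing, and every well $m$ has $G(m)=m$ and $G'(m)<1$. Fix $\eta,\kappa\in(0,1)$, independent of $\delta$, such that distinct wells are more than $4\eta$ apart and the functions
\[
k_m(g)=\eta+\sup_{|x-m|\le\eta}\partial_xT(x,g)
\]
satisfy $\Ex k_m(g)<\kappa$ for all $m\in\cW$. Set $\zeta=\delta^2$ and $\zeta_0=4\zeta/(1-\kappa)$. Choose an integer $r\ge12$ with $\kappa^r\le\zeta$, and let $\rho=100r$.

Let $M=Ps$. The \emph{label} $\ell_v$ is the well nearest to $M_v$, with ties broken by a fixed rule. Put $y_v=|M_v-\ell_v|$. A vertex is \emph{bad} if $y_v>\eta$, and an edge is \emph{cut} if its endpoints have different labels. Define
\[
q_v=1_{\{v\text{ is bad}\}}+D^{-1}\cdot\#\{\text{cut edges at }v\}.
\]
The \emph{noise fields} are
\[
z_v=s_v-\tanh(\beta M_v+g_v),\qquad T(m,g_v)-m,\qquad k_m(g_v)-\Ex k_m(g)\qquad(m\in\cW).
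\]
Given the field and the spins of one parity, the $z_v$ of the other parity are independent, centered and bounded. Hence, for each noise field $z'$ and each fixed vector $\alpha$, the sum $\langle\alpha,z'\rangle$ is $C\|\alpha\|_2^2$-subgaussian. A vertex $v$ is \emph{noisy} if $|Pz'(v)|>\zeta$ for some noise field $z'$. It is \emph{singular} if it is noisy or $q_v>0$.

\begin{prop}\label{prop:local}
Suppose that $v$ is not noisy and $m\in\cW$. Let $\mathcal N$ be the set of neighbors $u$ of $v$ with $|M_u-m|\le\eta$. Then $D^{-1}\sum_{u\sim v}k_m(g_u)\le\kappa$ and
\begin{equation}\label{eq:contract}
|M_v-m|\le3\zeta+\frac1D\sum_{u\in\mathcal N}k_m(g_u)|M_u-m|+\frac{2(D-|\mathcal N|)}{D}.
\end{equation}
Moreover, $y_v\le\zeta_0$ if there is no singular vertex within distance $r$ of $v$.
\end{prop}
\begin{proof}
The first claim holds because $\zeta$ is small. Up to an error of at most $\delta^3$,
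\[
s_u-m=z_u+[T(m,g_u)-m]+[T(M_u,g_u)-T(m,g_u)].
\]
Averaging over $u\sim v$ gives \eqref{eq:contract}. In the last claim, no vertex within distance $r$ of $v$ is bad, and all these vertices have the same label. Iterating \eqref{eq:contract} gives $y_v\le3\zeta/(1-\kappa)+\kappa^r\le\zeta_0$.
\end{proof}

\begin{prop}\label{prop:fat}
If $v$ is singular and no vertex within distance $2$ of $v$ is noisy, then the sum of $q$ over the ball of radius $4$ around $v$ is at least $cD$.
\end{prop}
\begin{proof}
Let $\gamma=(1-\kappa)\eta/10$ and suppose that the sum is below $\gamma D/4$. Then the ball contains fewer than $\gamma D/4$ bad vertices and fewer than $\gamma D^2/8$ cut edges.

Let $\dist(u,v)\le2$. We claim that all but $\gamma D$ of the neighbors of $u$ share a label $m$. Otherwise there are at least $\gamma D^2/2-d$ pairs $\{f,f'\}$ of orthogonal unit vectors with $\ell_{u+f}\ne\ell_{u+f'}$. Each pair gives its own cut edge at $u+f+f'$, and these are too many. Now \eqref{eq:contract} gives $|M_u-m|\le3\zeta+\kappa\eta+4\gamma\le\eta$. So $u$ is not bad, its label is $m$, and it lies on at most $\gamma D$ cut edges.

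In particular, $v$ can be singular only by lying on a cut edge. If a cut edge has both ends within distance $2$ of $v$, then at least $D/2$ of its $D$ unit translates are cut. Translating twice, we find at least $(D^2/4-D)/2$ cut edges in the ball, a contradiction.
\end{proof}

Choose, by a fixed rule, a maximal set of singular vertices at mutual distances greater than $10$, and partition it into singletons. As long as there are two parts $X',X''$ with $\dist(X',X'')\le\rho\min\{|X'|,|X''|\}$, merge them, again by a fixed rule. The final parts are the \emph{clusters}. A cluster is \emph{large} if it has at least $\sqrt{dL}$ points, and \emph{small} otherwise.

Let $X$ be the union of the large clusters. The \emph{interface} $\Gamma$ is the set of singular vertices in $X^{+10}$. Put
\[
n=|X|,\qquad t=\sum_{v\in\Gamma}q_v,\qquad\tau=\lceil t\rceil,
\]
and let $\nu$ be the number of noisy vertices in $\Gamma$.

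\subsection{Properties of the interface}

\begin{prop}\label{prop:tour}
A cluster of size $n'$ has diameter at most $4\rho(n')^{3/2}$. The set $X$ can be listed as $x_1,\dots,x_n$ so that, with $x_0=0$, we have $\sum_i\sqrt{\dist(x_{i-1},x_i)}\le C'n$.
\end{prop}
\begin{proof}
At each merger, join the two parts by a shortest link. If the smaller part has $j$ points, charge each of them $\sqrt{\rho/j}$. The part containing a point at least doubles whenever that point is charged, so each point pays at most $4\sqrt\rho$ in total. Thus the links of a cluster form a spanning tree, and the square roots of their lengths sum to at most $4\sqrt\rho\,n'$. Each link has length at most $\rho n'/2$, and the diameter bound follows.

List each large cluster in depth-first order, and use that $\sqrt{\dist}$ is a metric. The jump to a new cluster costs at most $\sqrt{dL}$, which is at most the size of that cluster.
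\end{proof}

The next proposition erases the small clusters.

\begin{prop}\label{prop:erase}
There are a function $\chi\colon\T\to\cW$ and a set $\Omega\subseteq\T$, disjoint from $X^{+2r}$, with the following properties.
\begin{enumerate}[(a)]
\item $\chi=\ell$ outside $\Omega$, all singular vertices lie in $\Omega\cup\Gamma$, and $y\le\zeta_0$ outside $\Omega\cup\Gamma^{+r}$.
\item $\chi$ changes exactly across the cut edges with endpoints in $\Gamma$. There are at most $Dt/2$ of them.
\item $|\Omega\cap\{\chi=m\}|\le CD^{-1}|\{\chi=m\}|$ for every $m\in\cW$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X'$ be a small cluster of size $n'$, and let $\Gamma'$ be the set of singular vertices in $(X')^{+10}$. Call $(X')^{+\rho n'/2}$ the \emph{zone} of $X'$. The zone is connected and is disjoint from $X^{+2r}$. Its diameter is $o(L)$, so we may regard it as a subset of $\Z^d$.

The cut edges of any unit square belong to a single cluster. Hence the increments of $\ell$ along the edges inside $\Gamma'$, extended by zero, sum to zero around every square. They are therefore the increments of a finitely supported function $\phi$ on $\Z^d$.

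Suppose that $\phi(v)\ne0$ and $\dist(v,\Gamma')=R$. Then $\phi(v+ie_2)\ne0$ for $|i|\le R$, so the lines in direction $e_1$ through these points all meet $\Gamma'$. As $\Gamma'$ has at most $21n'$ distinct second coordinates, $R\le11n'$. Thus
\[
\Omega'=\operatorname{supp}\phi\cup(\Gamma')^{+r}
\]
lies in the zone. Counting along lines gives $|\operatorname{supp}\phi|\le|\Gamma'|(\operatorname{diam}\Gamma'+1)$, and so $|\Omega'|\le D^{r+12}(n')^3$.

Let $\Omega$ be the union of the sets $\Omega'$, and let $\chi$ be $\ell$ minus the sum of the functions $\phi$. Then (b) holds by construction, and (a) follows from Proposition~\ref{prop:local}. By (b), $\chi$ is constant on each zone.

Fix a real number $m$ and consider the small clusters whose size lies in $[2^i,2^{i+1})$ and whose zone lies in $\{\chi=m\}$. Take a ball of radius $\rho2^i/2$ around one point of each. These balls are disjoint and lie in $\{\chi=m\}$. With $j=r+14$, each has at least $\binom dj2^{ij}\ge D^{r+13}2^{4i}$ vertices. So these clusters contribute at most $8D^{-1}2^{-i}|\{\chi=m\}|$ vertices to $\Omega$. Summing over $i$ proves the inequality in (c) for every real $m$. In particular, each value of $\chi$ is attained outside $\Omega$, and so is a well.
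\end{proof}

\begin{prop}\label{prop:decay}
We have $\sum_{v\in\Gamma^{+r}}(y_v-\zeta_0)_+\le C(t+\nu)$.
\end{prop}
\begin{proof}
Write $\bar y=(y-\zeta_0)_+$ and $k_v=k_{\ell_v}(g_v)\in[\eta,C]$. Let $U$ be the set of vertices of $\Gamma^{+r}$ that are neither bad nor noisy. For $v\in U$, inequality \eqref{eq:contract} and $3\zeta+\kappa\zeta_0\le\zeta_0$ give
\[
\bar y_v\le\frac1D\sum_{u\sim v,\ \ell_u=\ell_v}k_u\bar y_u+2q_v+2Pq(v).
\]
By Proposition~\ref{prop:erase}, only $u\in\Gamma^{+r}$ contribute to the sum, and only the values of $q$ on $\Gamma$ appear. Multiply by $k_v$ and sum over $v\in U$. For $u\in U$, the coefficient of $k_u\bar y_u$ on the right is at most $D^{-1}\sum_{v\sim u}k_{\ell_u}(g_v)\le\kappa$. There are at most $t+\nu$ other vertices in $\Gamma^{+r}$. Hence $(1-\kappa)\sum_{v\in U}k_v\bar y_v\le C(t+\nu)$.
\end{proof}

\subsection{Counting interfaces}

We now state the approximation theorem. It is proved in Section~\ref{sec:approx}. A \emph{configuration} means a pair $(g,s)$.

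\begin{thm}\label{thm:approx}
There is an event $\cR$ whose probability tends to $1$ as $L\to\infty$, on which $\nu\le t$, and there is a function $Y$ on $\cR$, such that the following hold.
\begin{enumerate}[(a)]
\item $Y$ determines $X$ and $\tau$. For each $\tau$ it takes at most $N^Ce^{H_0\tau}$ values, where $H_0=C'(\log D)^2/\sqrt D$.
\item Suppose that two configurations in $\cR$ have the same $Y$. Then their functions $\chi$ differ at no more than $C\tau$ vertices. Their functions $M$ differ by at most $C\zeta$ at all but $C'\tau D^{-1/3}$ vertices of $X^{+(2r-1)}$.
\item For each $m\in\cW$ and each configuration in $\cR$ there are sets $K_1,\dots,K_{1+\log_2L}$, the last of which is $\emptyset$ or $\T$, with $|K_i\triangle\{\chi=m\}|\le R_i\tau$. For each $\tau$, the set $K_i$ takes at most $N^Ce^{H_i\tau}$ values. Here $R_1=C\log D$ and $H_1=C'D^{-3}$, and for $i\ge2$,
\[
R_i=CD2^i,\qquad H_i=C'D^22^{-(i-1)(d-1)/2}.
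\]
\end{enumerate}
\end{thm}

\subsection{Comparison with a pure phase}

Put $\beta_m=\beta-2w_m$ and $\pi_m=(\beta_m,2mw_m)$. The derivative of $f_L(\beta-2w,2mw)$ in $w$ is $m^2-\Delta_m$. So for $w\le w_m$,
\begin{equation}\label{eq:ray}
f_L(\beta-2w,2mw)\le f_L(\pi)+w(m^2-\delta).
\end{equation}
By Lemma~\ref{lem:mf}, we have $|f_L(\pi)-f_*|\le\delta^3$ for large $d$, and the left side of \eqref{eq:ray} is at least $f_*+wm^2-\delta^3$. It follows that $w_m\le2\delta^2$. In particular $\beta_m>0$, and the conclusions of \eqref{eq:pure} hold at $\pi_m$.

For $K\subseteq\T$, let $\cH_K$ be the sum of the terms of $\cH$ that involve only spins in $K$. For $\sigma\colon\T\setminus K\to[-1,1]$, define
\[
Z_K^{\pi_m}(\sigma;g)=\sum_{s\in\{\pm1\}^K}\exp\Big(\cH_K^{\pi_m}(s)+\frac{\beta_m}{D}\sum_{uv\in\partial K,\ u\in K}s_u\sigma_v\Big).
\]
We write $m$ in place of $\sigma$ when $\sigma\equiv m$. Finally, let
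\[
\Psi_m(K)=\Ex\big[\log Z^{\pi_m}(g)\bigm|g|_K\big]-\Ex\log Z^{\pi_m}(g).
\]

\begin{prop}\label{prop:pure}
For every $m\in\cW$, every $K\subseteq\T$ and every value of the field,
\[
\log Z_K^{\pi_m}(m;g)\le f_L(\pi_m)|K|+\Big(\frac{\beta_*m^2}{2}+C\sqrt\delta\Big)\frac{|\partial K|}{D}+\Psi_m(K).
\]
Moreover, $\Psi_m(K)-\Psi_m(K')$ is $C|K\triangle K'|$-subgaussian for all fixed $K,K'$.
\end{prop}
\begin{proof}
We drop the superscript $\pi_m$ and keep $g$ fixed. Let $(g',s')$ be an independent configuration with parameters $\pi_m$, and let $\Ex'$ average over it. Let $\tilde g$ equal $g$ on $K$ and $g'$ elsewhere. Then
\[
\frac{Z(\tilde g)}{Z(g')}=\Ex'\Big[\frac{Z_K(s';g)}{Z_K(s';g')}\Bigm|g'\Big].
\]
Taking logarithms and applying Jensen's inequality, we get
\[
\Psi_m(K)\ge\Ex'\log Z_K(s';g)-\Ex'\log Z_K(s';g').
\]
Since $\log Z_K$ is convex in the boundary values, the first term on the right is at least $\log Z_K(\bar m;g)$. By \eqref{eq:pure}, this is at least $\log Z_K(m;g)-C\sqrt\delta|\partial K|/D$.

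The subtracted term equals $\Ent(s'_K\mid s'_{K^c},g')$ plus the mean of the terms of $\cH$ that involve a spin in $K$. Shearer's inequality \cite{CGFS} states that if some sets cover every index $j$ times, then the entropies of the corresponding marginals sum to at least $j$ times the total entropy. Applied to the $N$ translates of $K^c$, it gives $\Ent(s'_{K^c}\mid g')\ge(1-|K|/N)\Ent(s'\mid g')$. Therefore
\[
\Ent(s'_K\mid s'_{K^c},g')\le\frac{|K|}{N}\Ent(s'\mid g').
\]
Exactly $d|K|+|\partial K|/2$ edges meet $K$. So the subtracted term is at most $f_L(\pi_m)|K|+\beta_m\bar e|\partial K|/(2D)$, and \eqref{eq:pure} gives the first claim.

The function $\log Z$ is $1$-Lipschitz in each $g_v$. Thus $\Psi_m(K)-\Psi_m(K\cap K')$ is a sum of $|K\setminus K'|$ conditionally $C$-subgaussian martingale differences. The same holds with $K$ and $K'$ exchanged.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fin}}

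For each value of $Y$, fix one configuration in $\cR$ that takes this value, and mark its quantities with a superscript $0$. Let
\[
S(\lambda)=\{v\in(\Gamma^0)^{+r}:y_v^0>\lambda\}.
\]
By Proposition~\ref{prop:decay}, $\int_{\zeta_0}^\infty|S(\lambda)|\,d\lambda\le C\tau$. So there is a $\lambda\in[\delta^{1/2},\delta^{1/4}]$ for which $S=S(\lambda)$ and $B=|S|+\tau$ satisfy
\[
\lambda B\le C\tau/\log(1/\delta).
\]
Put $A_m=\{\chi^0=m\}\setminus S$. Let $F$ be the set of edges that do not lie inside a single $A_m$. Then $|F|\le DB$, and the endpoints of the edges of $F$ lie in $(\Gamma^0)^{+(r+1)}\subseteq X^{+(2r-1)}$. Define a profile $a$ by
\[
a_v=G(M_v^0)\quad(v\in S),\qquad a_v=m\quad(v\in A_m).
\]
All these objects are functions of $Y$. Outside $\cR$ we give $Y$ one additional value, set $\tau=0$, and take all the sets to be empty.

Call a quantity \emph{negligible} if its absolute value is at most $C\Ex\tau/\log(1/\delta)+o(N)$. Thus $\Ex[\lambda B]$ is negligible. By Theorem~\ref{thm:approx}(a), $\Ent(Y)\le H_0\Ex\tau+C\log N$. Since $B\le C'\tau$ and $d$ is large, $\Ent(Y)$ and $\sqrt{\Ent(Y)\Ex B}$ are negligible too.

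\subsubsection{Cutting the torus}
We have
\[
Nf_L(\pi)=\Ent(s\mid g)+\Ex\cH^\pi\le\Ent(Y)+\Ent(s\mid g,Y)+\Ex\cH^\pi .
\]
The complement of $\cR$ contributes $o(N)$ to the last two terms. Given $g$ and $Y$, use subadditivity of entropy, and apply the variational inequality on each $A_m$ and at each vertex of $S$. Up to a negligible error, this bounds $Nf_L(\pi)$ from above by the expectation of
\begin{equation}\label{eq:split}
\begin{split}
&\sum_m\Big(\log Z_{A_m}^{\pi_m}(m;g)+\cH_{A_m}^\pi-\cH_{A_m}^{\pi_m}-\frac{\beta_mm}{D}\sum_{uv\in\partial A_m,\ u\in A_m}s_u\Big)\\
&\qquad+\sum_{v\in S}\Big(\log2\cosh(\beta_*M_v^0+g_v)-\beta_*M_v^0s_v\Big)+\frac\beta D\sum_{uv\in F}s_us_v .
\end{split}
\end{equation}

\subsubsection{Replacing the spins by the profile}
We claim that, in the sums over $\partial A_m$, $S$ and $F$ in \eqref{eq:split}, we may replace $s$ by $a$ at negligible cost.

Let $\hat s_v=T(M_v^0,g_v)$ and $\hat z_v=\hat s_v-G(M_v^0)$. An endpoint of an edge of $F$ that is not in $S$ has $y_v^0\le\lambda$. With Theorem~\ref{thm:approx}(b), this gives
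\[
|s_v-\hat s_v-z_v|\le C\lambda\quad\text{and}\quad|\hat s_v-a_v-\hat z_v|\le C\lambda
\]
for all but $C'\tau D^{-1/3}$ of these endpoints. For $uv\in F$ with $u$ even and $v$ odd, write
\[
s_us_v-a_ua_v=(s_u-\hat s_u)s_v+\hat s_u(s_v-\hat s_v)+(\hat s_u-a_u)\hat s_v+a_u(\hat s_v-a_v).
\]
Up to a negligible error, it remains to bound the expectations of $D^{-1}$ times the sums over $F$ of
\[
z_us_v,\qquad\hat s_uz_v,\qquad\hat z_u\hat s_v,\qquad a_u\hat z_v .
\]
Fix a value of $Y$ and view these sums as functions of an unconditioned configuration. In the first two, condition on the field and on the spins of the appropriate parity. In the third, condition on the field at the odd vertices. Each of the four is then a linear combination of independent, centered, bounded variables. The coefficients are at most $1$ in absolute value, and their absolute values sum to at most $B$. So each sum is $CB$-subgaussian, and its expectation is negligible by Lemma~\ref{lem:select}.

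The terms that are linear in $s$ are treated in the same way. Lemma~\ref{lem:select} also lets us replace $\log2\cosh(\beta_*M_v^0+g_v)$ by $\Lambda(\beta_*M_v^0)$. Finally, in the sums over $\partial A_m$ and $F$ we may replace $\beta_m$ and $\beta$ by $\beta_*$.

\subsubsection{The disorder}
Apply Proposition~\ref{prop:pure} with $K=A_m$. The error $C\sqrt\delta|\partial A_m|/D$ is at most $C\lambda B$. We show that $\Ex\Psi_m(A_m)$ is negligible.

Let $K_0=A_m$. For $i\ge1$, let $K_i$ be the sets given by Theorem~\ref{thm:approx}(c) for the configuration chosen for $Y$. Then $\Ent(K_i)\le H_i\Ex\tau+C\log N$ for all $i\ge0$. Also $|K_i\triangle K_{i+1}|\le\min\{N,CR_{i+1}\tau\}$. By Lemma~\ref{lem:select},
\[
|\Ex[\Psi_m(K_i)-\Psi_m(K_{i+1})]|\le C\sqrt{(H_i+H_{i+1})R_{i+1}}\;\Ex\tau+C\sqrt{N\log N}.
\]
The last set takes at most two values, so it contributes $O(\sqrt N)$. Summing over $i$ gives
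\[
|\Ex\Psi_m(A_m)|\le C'D^{-1/5}\Ex\tau+o(N),
\]
which is negligible.

\subsubsection{The cost of the interface}
Every edge at a vertex of $S$ lies in $F$. Hence
\[
\sum_{uv\in F}2a_ua_v=D\sum_{v\in S}a_v^2+\sum_mm^2|\partial A_m|-\sum_{uv\in F}(a_u-a_v)^2 .
\]
After this substitution, the terms $m^2|\partial A_m|$ cancel. For $v\in S$, the convex function $x\mapsto\Lambda(x)-xa_v$ is minimized at $x=\beta_*M_v^0$. Comparing with $x=\beta_*a_v$ gives
\[
\Lambda(\beta_*M_v^0)-\beta_*M_v^0a_v+\tfrac{\beta_*}{2}a_v^2\le-V(a_v).
\]
Recall that $|f_L(\pi)-f_*|\le\delta^3$, and that $N=|S|+\sum_m|A_m|$ on $\cR$. We conclude that, up to a negligible error,
\begin{equation}\label{eq:balance}
\Ex\,\mathcal C\le\Ex\sum_m\Big((f_L(\pi_m)-f_L(\pi))|A_m|+\cH_{A_m}^\pi-\cH_{A_m}^{\pi_m}\Big),
\end{equation}
where
\[
\mathcal C=\sum_{v\in S}(V(a_v)-\min V)+\frac{\beta_*}{2D}\sum_{uv\in F}(a_u-a_v)^2 .
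\]
Each bad vertex of $\Gamma^0$ lies in $S$. It contributes at least $c$ to $\mathcal C$, because $G$ is continuous, injective and fixes the wells. If $v\in\Gamma^0$ is not bad, then $|a_v-\ell_v^0|\le\eta$. So each cut edge of $\Gamma^0$ with no bad endpoint contributes at least $c/D$. Each bad vertex lies on at most $D$ cut edges. Therefore $\mathcal C\ge ct^0\ge c(\tau-1)$.

\subsubsection{The cost of the domains}
By \eqref{eq:ray}, the $m$th summand in \eqref{eq:balance} is at most
\[
w_m\Big(\sum_{v\in A_m}(s_vM_v-2ms_v+m^2-\delta)+CB\Big).
\]
We have
\[
s_vM_v-2ms_v+m^2=(s_v-m)(M_v-m)+m(M_v-s_v),
\]
and the sum of $M_v-s_v$ over $A_m$ is at most $2|\partial A_m|/D\le2B$ in absolute value. By Theorem~\ref{thm:approx}(b), all but $C\tau$ vertices of $A_m$ have $\chi=m$, and $|\{\chi=m\}|\le|A_m|+CB$. Propositions~\ref{prop:erase} and~\ref{prop:decay} now give
\[
\sum_{v\in A_m}|M_v-m|\le(\zeta_0+C/D)|A_m|+CB\le\tfrac\delta4|A_m|+CB .
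\]
So the $m$th summand is at most $-\frac\delta2w_m|A_m|+Cw_mB$. The expectation of the last term is negligible, because $w_m\le2\delta^2\le\lambda$. Altogether,
\[
c\,\Ex\tau+\frac\delta2\sum_mw_m\Ex|A_m|\le\frac{C\,\Ex\tau}{\log(1/\delta)}+o(N).
\]
The constants $c$ and $C$ do not depend on $\delta$. For small $\delta$ it follows that $\Ex\tau=o(N)$ and $\sum_mw_m\Ex|A_m|=o(N)$. The first estimate gives $\Ex|S|=o(N)$, and hence $\sum_m\Ex|A_m|=N-o(N)$. The second then gives $\min_mw_m\to0$. \qed

\section{Approximating interfaces}\label{sec:approx}

It remains to prove Theorem~\ref{thm:approx}. The \emph{length} of a sequence $x_1,\dots,x_p$ of vertices will mean $\sum_i\sqrt{\dist(x_{i-1},x_i)}$, where $x_0=0$.

\begin{lemma}\label{lem:seq}
(a) There are at most $\exp(C'n\sqrt D\log D)$ possibilities for a set $X$ of size $n$.

(b) If $p\le\tau$, then there are at most $\exp(C'D\sqrt{p\tau})$ sequences of $p$ vertices with length at most $C'\tau$.
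\end{lemma}
\begin{proof}
Let $u_i$ be the least positive integer with $\dist(x_{i-1},x_i)\le u_i^2$. A ball of radius $u^2$ has at most $\min\{(D+1)^{u^2},(3u^2)^d\}$ vertices. Considering $u^2\le d$ and $u^2>d$ separately, we see that this is at most $\exp(Cu\sqrt D\log D)$.

In (a), Proposition~\ref{prop:tour} gives $\sum u_i\le C'n$. There are $e^{C'n}$ such sequences $(u_i)$, and the bound follows.

In (b), $\sum u_i\le C'\tau$, so there are at most $(C'\tau/p)^p$ sequences $(u_i)$. For each of them, $\prod(3u_i^2)^d\le(C'\tau/p)^{2dp}$ by the inequality of arithmetic and geometric means. Finally, $p\log(C'\tau/p)\le2\sqrt{C'p\tau}$.
\end{proof}

\subsection{Irregular interfaces}

\begin{lemma}\label{lem:noise}
Consider at most $C$ random fields $z'$ such that $\langle\alpha,z'\rangle$ is $C\|\alpha\|_2^2$-subgaussian for every $\alpha$. Call $v$ \emph{deviant} if $|Pz'(v)|>\zeta$ for one of them. Let $Q$ be a fixed set and let $j\ge1$ be an integer with $|Q|\le D^{C'}j$. With probability at least $1-e^{-c'Dj}$, the set $Q$ contains fewer than $Dj$ deviant vertices, and it contains no $j$ deviant vertices at mutual distances at least $3$.
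\end{lemma}
\begin{proof}
If either conclusion fails, then there is a set $U\subseteq Q$ of $j$ deviant vertices with $\|P1_U\|_2^2\le2j/D$. For separated vertices this is clear. Given a set $U_0$ of $Dj$ deviant vertices, a uniformly random $j$-subset $U$ satisfies
\[
\Ex\|P1_U\|_2^2\le j/D+D^{-2}\|P1_{U_0}\|_2^2\le2j/D .
\]
There are at most $D^{C'j}$ ways to choose $U$ together with a field and a sign for each of its vertices. For each choice, the corresponding signed sum of the values $Pz'(v)$ is $Cj/D$-subgaussian. It exceeds $\zeta j$ with probability at most $e^{-c\zeta^2Dj}$, and a union bound completes the proof.
\end{proof}

Apply the lemma to the noise fields, for every possible $X$ of size $n\ge\sqrt{dL}$, with $Q=X^{+10}$ and $j=\lceil nD^{-1/3}\rceil$. By Lemma~\ref{lem:seq}(a), the total probability of failure is at most
\[
\sum_{n\ge\sqrt{dL}}\exp\big(C'n\sqrt D\log D-c'nD^{2/3}\big),
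\]
which tends to $0$ as $L\to\infty$. Let $\cR_1$ be the event that there is no failure.

On $\cR_1$, at least half of the points of $X$ have no noisy vertex within distance $2$. The balls of radius $4$ around the points of $X$ are disjoint, so Proposition~\ref{prop:fat} gives
\begin{equation}\label{eq:regular}
n\le Ct/D\qquad\text{and}\qquad\nu\le2nD^{2/3}\le CtD^{-1/3}.
\end{equation}
In particular, $\nu\le t$, and either $X=\emptyset$ or $\tau\ge\sqrt L$.

\subsection{Constructing the coarse approximations}

We work on $\cR_1$. Fix $\lfloor d/j_0\rfloor$ disjoint sets of $j_0=\lceil10\log_2D\rceil$ coordinate directions each. Let $J$ be one of these sets along which $\chi$ changes least often. By Proposition~\ref{prop:erase}(b), $\chi$ changes across at most $C\tau\log D$ edges in the directions of $J$.

The \emph{blocks of level $1$} are the boxes with side $2$ in the directions of $J$ and side $1$ in the others. For $i\ge2$, the \emph{blocks of level $i$} are the cubes of side $2^{i-1}$. At each level we use the standard tiling of $\T$. For $m\in\cW$, let $K_i$ be the union of the blocks of level $i$ in which $\chi=m$ at more than half of the vertices. Lemma~\ref{lem:box}, applied in each block, gives $|K_i\triangle\{\chi=m\}|\le R_i\tau$.

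To count the possibilities for $K_i$, let the blocks have volume $\omega$ and largest side $l$. Consider two adjacent blocks, exactly one of which lies in $K_i$. By Lemma~\ref{lem:box}, their union contains at least $\omega/(4l)$ edges across which $\chi$ changes. An edge lies in at most $D$ such unions. So the number $p$ of such pairs satisfies
\[
p\le2D^2l\tau/\omega\le\tau .
\]
Each pair is determined by a vertex of $\Gamma$ in it and a direction. List these vertices in the order of nearby points of $X$, as given by Proposition~\ref{prop:tour}. The resulting sequence has length at most $C'(n+p)\le C'\tau$. The pairs, the set $J$ and the status of one block together determine $K_i$. By Lemma~\ref{lem:seq}(b), the number of possibilities is at most
\[
N^C\exp\big(C'D^2\tau\sqrt{l/\omega}\big).
\]
At level $1$ we have $l=2$ and $\omega\ge D^{10}$. At level $i\ge2$ we have $l=2^{i-1}$ and $\omega=l^d$. This proves part (c) of Theorem~\ref{thm:approx}.

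Let $\hat\chi$ equal $m$ on the set $K_1$ that belongs to $m$, for each $m\in\cW$, and let it be $0$ elsewhere. Then $\hat\chi\ne\chi$ at no more than $C\tau\log D$ vertices, and all of them lie in blocks of level $1$ that meet $\Gamma$. By Lemma~\ref{lem:seq}(a) and \eqref{eq:regular}, for each $\tau$ the triple $(X,J,\hat\chi)$ takes at most $N^C\exp(C'\tau\log D/\sqrt D)$ values.

For each $\tau\ge\sqrt L$ and each such triple, apply Lemma~\ref{lem:noise} to the field
\[
z^*_v=T(\hat\chi_v,g_v)-G(\hat\chi_v),
\]
with $Q=X^{+2r}$ and $j=\lceil\tau D^{-4/3}\rceil$. Each application fails with probability at most $\exp(-c'\tau D^{-1/3})$, so the total probability of failure again tends to $0$. Let $\cR$ be the part of $\cR_1$ on which there is no failure. On $\cR$, we have $|Pz^*|\le\zeta$ at all but $2\tau D^{-1/3}$ vertices of $X^{+2r}$.

\subsection{Sampling the remainder}

The last step plays the role of the dominating set proposition of \cite{PS}. In this linear form it is Maurey's empirical method \cite{Pi}.

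\begin{lemma}\label{lem:sample}
Let $p\ge\sqrt D$ and let $Q$ be a set with $|Q|\le D^{C'}p$. There is a family of at most $\exp(C'p\log D/\sqrt D)$ functions with the following property. For every $\xi\colon\T\to[-2,2]$ that is supported on at most $p$ vertices of $Q$, some $\hat\xi$ in the family satisfies $\|P(\xi-\hat\xi)\|_2^2\le12p/\sqrt D$.
\end{lemma}
\begin{proof}
Independently for each $u$, let $\hat\xi_u=2\sqrt D\operatorname{sign}\xi_u$ with probability $|\xi_u|/(2\sqrt D)$, and let $\hat\xi_u=0$ otherwise. Then $\Ex\hat\xi=\xi$ and
\[
\Ex\|P(\xi-\hat\xi)\|_2^2=D^{-1}\sum_u\operatorname{Var}\hat\xi_u\le4p/\sqrt D .
\]
The expected size of the support of $\hat\xi$ is at most $p/\sqrt D$. By Markov's inequality, some outcome exceeds neither bound by more than a factor of $3$. So we may take the family of all functions with values in $\{0,\pm2\sqrt D\}$ that are supported on at most $3p/\sqrt D$ vertices of $Q$.
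\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:approx}}]
Only (a) and (b) remain. If $X=\emptyset$, then $\tau=0$ and $\chi$ is constant, and we let $Y$ record this constant. Suppose now that $X\neq\emptyset$.

Let $Q$ be the union of the blocks of level $1$ that meet $X^{+2r}$, so that $|Q|\le D^{C'}\tau$. Define $\xi'=\chi-\hat\chi$. Define $\xi_u=T(M_u,g_u)-T(\hat\chi_u,g_u)$ at those $u\in X^{+2r}$ where $\hat\chi_u\ne\chi_u$ or $y_u>2\zeta_0$, and put $\xi_u=0$ elsewhere. By Propositions~\ref{prop:erase} and~\ref{prop:decay}, both functions are supported on at most $p=C\tau\log D$ vertices of $Q$. Let $\hat\xi$ and $\hat\xi'$ be their approximations from Lemma~\ref{lem:sample}, and set
\[
Y=(\tau,X,J,\hat\chi,\hat\xi,\hat\xi').
\]
The counts above prove (a).

For $u\in X^{+2r}$ we have $\chi_u=\ell_u$, and therefore
\[
|s_u-G(\hat\chi_u)-z_u-z_u^*-\xi_u|\le C\zeta .
\]
Averaging over the neighbors of a vertex $v\in X^{+(2r-1)}$ gives
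\[
\big|M_v-P\big(G(\hat\chi)+\hat\xi\big)(v)\big|\le C\zeta,
\]
unless $v$ is noisy, or $|Pz^*(v)|>\zeta$, or $|P(\xi-\hat\xi)(v)|>\zeta$. By \eqref{eq:regular}, the definition of $\cR$ and Lemma~\ref{lem:sample}, there are at most $C'\tau D^{-1/3}$ such exceptions. The function $P(G(\hat\chi)+\hat\xi)$ is determined by $Y$. This proves the statement about $M$ in (b).

Finally, let $\psi$ be the difference of the functions $\chi$ of two configurations with the same $Y$. They share $\hat\chi$ and $\hat\xi'$, so $\|P\psi\|_2^2\le48p/\sqrt D\le\tau$. Proposition~\ref{prop:erase}(b) gives $\|\psi-P\psi\|_1\le C\tau$. Wherever $\psi\ne0$ we have $|\psi|>4\eta$, so one of $|P\psi|$ and $|\psi-P\psi|$ exceeds $2\eta$ there. Hence $\psi\ne0$ at no more than $C\tau$ vertices.
\end{proof}

\end{document}
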